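\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Trop}{Trop}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand\from\colon

\title{The growth rate of a free group endomorphism \\ in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The growth rate of an automorphism of the free group $F_n$ is usually found by constructing a relative train track map, a procedure with no known polynomial time bound. We prove that the growth rate of an arbitrary endomorphism of $F_n$ can be computed exactly in polynomial time, with the rank $n$ part of the input and the endomorphism given in compressed form. In particular, the entropy of a braid can be computed in time polynomial in both its length and its number of strands. The algorithm rests on an asymptotic formula for the lengths of iterates whose error term is polynomial in the size of the endomorphism.
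\end{abstract}

\section{Introduction}

Let $F_n$ be the free group with basis $a_1,\ldots,a_n$. We write $|w|$ and $|w|_c$ for the lengths of the reduced and cyclically reduced forms of $w\in F_n$. The \emph{size} of an endomorphism $\Phi$ is $\|\Phi\|=\sum_i|\Phi(a_i)|$. Size is submultiplicative, so the \emph{growth rate}
$$
\lambda(\Phi)=\lim_{k\to\infty}\|\Phi^k\|^{1/k}=\inf_{k\ge1}\|\Phi^k\|^{1/k}
$$
is defined. For an automorphism it depends only on the class in $\Out(F_n)$. It is the largest expansion factor of that class, or $1$ if there are none \cite{BH,BFH}. If $\Phi$ is induced by a homeomorphism of a punctured surface, then $\log\lambda(\Phi)$ is the least topological entropy in the isotopy class \cite{Bowen,FLP}.

On a fixed surface, the analogous invariants can be computed efficiently. Bell and Webb \cite{BW} find the Nielsen--Thurston type of a mapping class in time polynomial in its word length. Margalit, Strenner, Taylor and Yurtta\c s \cite{MSTY} find the expansion factor of a pseudo-Anosov class in quadratic time. For the Nielsen--Thurston type, Baroni \cite{Baroni} gives a bound that is also polynomial in the complexity of the surface.

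Much less is known for free groups. The growth rate of an automorphism can be read from a relative train track map, and such maps can be constructed \cite{BH,FH}, but the construction comes with no estimate of its running time. In an appendix to \cite{Kapovich}, Bell shows that for fixed $n$ the Bestvina--Handel algorithm finds either an irreducible train track map or a reduction in time polynomial in $\|\Phi\|$. This gives $\lambda(\Phi)$ when $\Phi$ is irreducible, in time exponential in the word length of $\Phi$. We know of no published polynomial bound for computing $\lambda(\Phi)$ in general, even when $n$ is fixed and the words $\Phi(a_i)$ are written out in full.

Our main result gives such a bound with no restriction on $\Phi$ or on the rank. A \emph{straight line program} is a list of rules, each defining a word as a letter or as the product of two earlier words. A program with $m$ rules can define a word of length exponential in $m$. To \emph{compute} a real algebraic number means to find its minimal polynomial and an isolating interval.

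\begin{thm}\label{algorithm}
There is a deterministic algorithm which, given straight line programs for the images $\Phi(a_1),\ldots,\Phi(a_n)$ under an endomorphism $\Phi$ of $F_n$, computes $\lambda(\Phi)$. Its running time is bounded by a polynomial in the length of the input, and this polynomial does not depend on $n$.
\end{thm}

\begin{cor}\label{applications}
The following can be computed in time polynomial in $m+n$.
\begin{enumerate}
\item The growth rate of a product of $m$ Nielsen automorphisms of $F_n$.
\item The exponential of the topological entropy of a braid on $n$ strands with $m$ crossings.
\item Both $\lambda(\Phi)$ and $\lambda(\Phi^{-1})$, given the words $\Phi(a_i)$ for an automorphism $\Phi$ of size $m$.
\end{enumerate}
\end{cor}

The algorithm looks only at the lengths of polynomially many iterates. For a fixed automorphism, the eventual behavior of these lengths is understood through train tracks; see \cite{Levitt}. What we need is an estimate that holds from the first iterate on, with explicit dependence on $\Phi$. Throughout the paper $C$ denotes an effectively computable absolute constant, whose value may change from line to line.

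\begin{thm}\label{expansion}
Suppose that $\Phi$ is an endomorphism of $F_n$, that $w\in F_n$, and that $(s_k)$ is either of the sequences $(|\Phi^k(w)|)$, $(|\Phi^k(w)|_c)$. Let $E=(2+\|\Phi\|+|w|)^{Cn^C}$. There are at most $4n$ complex numbers $\alpha$ with $1<|\alpha|\le\lambda(\Phi)$, and non-zero polynomials $p_\alpha$ of degree less than $4n$, such that
$$
\Bigl|\,s_k-\sum_\alpha p_\alpha(k)\,\alpha^k\Bigr|\le E\,(k+1)^{4n}\qquad\text{for all }k\ge0 .
$$
The coefficients of $p_\alpha$ are bounded by $E$. Each $\alpha$ is a root of a non-zero integer polynomial of degree at most $4n$ with coefficients bounded by $E$.
\end{thm}

In particular, if $\lambda=\lambda(\Phi)\ne0$ then
$$
\lambda^k\le\|\Phi^k\|\le(2+\|\Phi\|)^{Cn^C}(k+1)^{4n}\lambda^k,
$$
just as for the powers of an integer matrix. We also show that exponential growth cannot be postponed, however large $\Phi$ may be.

\begin{thm}\label{dichotomy}
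With the notation of Theorem~\ref{expansion}, either $s_k\le E(k+1)^{4n}$ for all $k$, or $(s_k)$ grows exponentially and
$$
\max_{k\le K}s_k\ge\frac1{4n}\,2^{K/(Cn^5)}\qquad\text{for all }K\ge0 .
$$
Given straight line programs for $\Phi$ and $w$, one can decide in polynomial time which case occurs.
\end{thm}

\subparagraph{Methods of proof.} Our main estimate resembles the controlled inverse of Handel and Mosher \cite{HM}. To compare the expansion factors of an outer automorphism and its inverse, they factor a map into Stallings folds. They show that the folds can be chosen so that undoing them costs only a bounded power of the size of the map. We read their estimate from the side of $\Psi=\Phi^{-1}$: if $\Psi$ cancels the words $\Phi(a_i)$, of length at most $A$, down to single letters, then its size is at most a power of $A$. The cost of going back through the folds is thus governed by the words that are being tightened.

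Our estimate concerns arbitrary words of length at most $A$ and arbitrary injective $\Psi$. The cancellation among the images of these words no longer determines $\Psi$, but it imposes linear equations on their lengths. These equations have a controlled inverse: a length function that satisfies them up to an error $\delta$ is within $\delta$ times a power of $A$ of an exact solution. By bounded cancellation, following $\Psi$ by another map introduces only a small error. This leads to the following proposition, in which the size of $\Psi$ does not appear.

\begin{prop}\label{persistent}
Suppose that $\Psi$ is an injective endomorphism of $F_n$ and that $g_0,\ldots,g_{4n}\in F_n$ have length at most $A\ge1$. Let $B=(2nA)^{Cn^2}$. There are integers $c_i$, not all zero, with $|c_i|\le B$, such that
$$
\Bigl|\,\sum_{i=0}^{4n}c_i\,|\Theta\Psi(g_i)|\,\Bigr|\le B\,\|\Theta\|
$$
for every injective endomorphism $\Theta$ of $F_n$.
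\end{prop}

In section~\ref{main} we state our main technical result, Proposition~\ref{technical}, and deduce Proposition~\ref{persistent} from it. Taking $g_i=\Phi^i(w)$, $\Psi=\Phi^K$ and $\Theta=\Phi^j$ shows that $(s_k)$ nearly satisfies a linear recurrence near each time $K$. In section~\ref{recurrences} we patch these recurrences together to prove Theorems~\ref{expansion} and~\ref{dichotomy}. In section~\ref{computing} we find one of them by lattice reduction and read off the growth rate.

The last two sections prove Proposition~\ref{technical}. In section~\ref{folding} we show that the folds which tighten our words can still be carried out after their lengths are perturbed. In section~\ref{degrees} we bound the coefficients of the resulting equations. Handel and Mosher obtain their bound by an induction on filtrations. Ours comes from a count of degrees of polynomials, which gives explicit dependence on $n$. Remark~\ref{recover} shows that their estimate is a special case of ours.

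Several ideas are borrowed. The gluing construction in section~\ref{folding} is the usual one for systems of isometries. Gaboriau and Levitt \cite{GL} used it to bound the rank of the group of lengths of a tree, and Proposition~\ref{technical} can be viewed as an effective version of such a bound. The interpretation of lengths as valuations goes back to Morgan and Shalen \cite{MoS}, and Hadari \cite{Hadari} related growth rates to degrees on character varieties. The degree count is Perron's classical argument, and it is close in spirit to Gabber's bound on the degree of the inverse of a polynomial automorphism \cite{BCW}.

\paragraph{Remark.} Train tracks play no part in the proofs, and the algorithm does not construct one. It finds only the largest expansion factor. For an individual word we decide whether growth is exponential, but we do not compute its rate.

\section{Preliminaries}\label{prelim}

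\paragraph{Bounded cancellation.} Let $T$ be the Cayley tree of $F_n$. For a finitely generated subgroup $G<F_n$, let $T_G$ be the subtree spanned by $G$. Let $V(G)$ be the number of edges of the Stallings graph $G\backslash T_G$. This is at most the total length of any generating set of $G$. A maximal tree in the Stallings graph determines a basis of $G$. In this basis each $g\in G$ has length at most $|g|$, and is conjugate in $G$ to an element of length at most $|g|_c$.

We use the following standard form of Cooper's lemma \cite{Cooper}.

\begin{lemma}\label{bcc}
Suppose that the endomorphism $\Theta$ of $F_n$ is injective on $G$. If $u,v,p$ are vertices of $T_G$ with $p\in[u,v]$, then $\Theta(p)$ is within $V(G)\|\Theta\|$ of $[\Theta(u),\Theta(v)]$.
\end{lemma}

\begin{proof}
The map from $G\backslash T_G$ to the rose determined by $\Theta$ is $\pi_1$-injective. By \cite{Stallings} it factors as the collapse of a forest, a subdivision, at most $V(G)\|\Theta\|$ folds of single edges, and an immersion. Each fold is a homotopy equivalence, so in the universal cover it sends a geodesic into the $1$-neighborhood of the geodesic joining the images of its endpoints. The other maps send geodesics to geodesics. Folds and immersions do not increase distances, so the constants add.
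\end{proof}

\paragraph{Algebraic numbers.} Let $h$ be the absolute logarithmic Weil height, so that $h(\alpha^j)=j\,h(\alpha)$ for $j\ge1$.

\begin{lemma}\label{numbers}
Suppose that $\alpha$ and $\beta$ are roots of non-zero integer polynomials of degree at most $d$ with coefficients bounded by $H\ge2$.
\begin{enumerate}
\item $|\alpha|\le H+1$ and $h(\alpha)\le\log((d+1)H)$.
\item Each of $|\alpha-\beta|$ and $\bigl||\alpha|-|\beta|\bigr|$ is either zero or at least $H^{-Cd^C}$.
\item If $|\alpha|>1$ then $h(\alpha)\ge1/(Cd^2)$.
\end{enumerate}
\end{lemma}

Item (1) is standard. Item (2) is Liouville's inequality applied to $\alpha-\beta$ and to $\alpha\bar\alpha-\beta\bar\beta$; see Chapter~1 of \cite{BoG}. Item (3) is a weak form of Dobrowolski's theorem \cite{Dob}.

\paragraph{Computation.} A straight line program for the reduced form of a word can be found in polynomial time from a program for the word; see \cite{Lohrey} and Theorem~3.3 of \cite{Schleimer}. To compute $|w|$ uniformly in $n$, embed $F_n$ in $F(a,b)$ by $a_i\mapsto b^iab^{-i}$ and count the letters $a^{\pm1}$ in the reduced image. Note also that $|w|_c=|w^2|-|w|$. Programs for $\Phi^k$ are obtained by stacking $k$ copies of the programs for $\Phi$. Thus $|\Phi^k(w)|$ and $|\Phi^k(w)|_c$ can be computed in time polynomial in $k$ and the length of the input.

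By \cite{LLL}, integer polynomials can be factored in polynomial time. By the same paper, in a sublattice of $\Z^N$ of rank $d+1$ one can find in polynomial time a non-zero vector at most $2^{d/2}$ times as long as the shortest. We also use the standard fact that the complex roots of an integer polynomial can be approximated in time polynomial in its length and the number of digits required.

\section{The Main Proposition}\label{main}

Fix a non-trivial free group $G$ of rank at most $n$, a basis of $G$, and an integer $A\ge1$. Let $S$ and $I$ be the balls in $G$ of radius $A$ and $2A$, so that $I=S^{-1}S$. A homomorphism $\Psi$ from $G$ to a free group with a chosen finite basis has a \emph{length vector} $\ell_\Psi\in\R^I$, given by $\ell_\Psi(g)=|\Psi(g)|$.

A linear form on $\R^I$ is \emph{short} if it is a sum of at most four terms $\pm x(g)$. For $g_1,\ldots,g_4\in S$, the associated \emph{overlap form} is the short form
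$$
x(g_1^{-1}g_3)+x(g_2^{-1}g_4)-x(g_1^{-1}g_4)-x(g_2^{-1}g_3).
$$
Up to sign, its value at $\ell_\Psi$ is twice the length of the intersection of the segments $[\Psi(g_1),\Psi(g_2)]$ and $[\Psi(g_3),\Psi(g_4)]$.

\begin{defn}
The \emph{equations of $\Psi$} are the form $x(1)$, the forms $x(g)-x(g^{-1})$ for $g\in I$, and those overlap forms that vanish at $\ell_\Psi$. Their common kernel is denoted $L(\Psi)$.

A subspace $L\subset\R^I$ is \emph{$H$-bounded} if there is a set $J\subset I$ with $|J|\le4n$ such that the projection $L\to\R^J$ is an isomorphism, and every coordinate is given on $L$ by
$$
x(g)=\frac1{q_g}\sum_{j\in J}r_{gj}\,x(j)
$$
for integers $q_g$, $r_{gj}$ with $1\le q_g\le H$ and $|r_{gj}|\le H$.
\end{defn}

\begin{prop}\label{technical}
Let $H=(11nA)^{4n}$.
\begin{description}
\item[(1)] For every $\Psi$, the vector $\ell_\Psi$ lies in an $H$-bounded subspace.
\item[(2)] If $\Psi$ is injective then all of $L(\Psi)$ lies in an $H$-bounded subspace.
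\end{description}
\end{prop}

The proof is in sections~\ref{folding} and~\ref{degrees}. We apply the proposition through the next lemma, whose second item is the controlled inverse mentioned in the introduction. Its bounds do not involve the cardinality of $I$.

\begin{lemma}\label{cramer}
Suppose that $L$ is $H$-bounded, with $H$ as above. Let $B=(2nA)^{Cn^2}$.
\begin{enumerate}
\item The restrictions to $L$ of any $4n+1$ short forms satisfy a non-trivial integer linear relation with coefficients bounded by $B$.
\item If each form in a family of short forms has absolute value at most $\delta$ at $x\in L$, then they all vanish at some $y\in L$ with $\|x-y\|_\infty\le B\delta$. If $x$ is rational then so is $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $L$ with $\R^J$. After multiplication by a positive integer at most $H^4$, a short form becomes an integer row vector with entries bounded by $4H^4$. The minors of a matrix of such rows are bounded by $(4n)!\,(4H^4)^{4n}$. Item (1) follows from Cramer's rule.

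For (2), choose a maximal subfamily that is linearly independent on $L$, and a non-zero maximal minor of its matrix. Cramer's rule for this minor gives $x'\in L$ at which the subfamily takes the same values as at $x$, with $\|x'\|_\infty\le B\delta$. Put $y=x-x'$. On $L$, every form in the family is a combination of the chosen ones, so it vanishes at $y$.
\end{proof}

To handle endomorphisms that are not injective we need Proposition~\ref{persistent} for subgroups. The statement in the introduction is the case $G=F_n$ of the following.

\begin{prop}\label{subgroup}
Let $\nu$ be either $|\cdot|$ or $|\cdot|_c$. Suppose that $G<F_n$ has rank at most $n$, that $\Psi\from G\to G$ is an injective homomorphism, and that $g_0,\ldots,g_{4n}\in G$ satisfy $\nu(g_i)\le A$. Let $B=(2nA)^{Cn^2}$. There are integers $c_i$, not all zero, with $|c_i|\le B$, such that
$$
\Bigl|\,\sum_i c_i\,\nu(\Theta\Psi(g_i))\Bigr|\le B\,V(G)\,\|\Theta\|
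$$
for every endomorphism $\Theta$ of $F_n$ that is injective on $G$.
\end{prop}

\begin{proof}[Proposition~\ref{technical} implies Proposition~\ref{subgroup}]
We may assume that $G$ is non-trivial. Give $G$ the basis described in section~\ref{prelim}. After conjugating the $g_i$ in $G$ in the cyclic case, we have $g_i\in S$. Let $\xi_i$ be the short form $x(g_i)$, or $x(g_i^2)-x(g_i)$ in the cyclic case. Then $\xi_i(\ell_{\Theta\Psi})=\nu(\Theta\Psi(g_i))$. Proposition~\ref{technical}(2) and Lemma~\ref{cramer}(1) provide integers $c_i$, independent of $\Theta$, such that $\sum c_i\xi_i$ vanishes on $L(\Psi)$.

Let $\delta=V(G)\|\Theta\|$. We claim that each equation of $\Psi$ has absolute value at most $4\delta$ at $\ell_{\Theta\Psi}$. Only the overlap forms need to be checked. Such a form corresponds to segments $[u_1,u_2]$ and $[u_3,u_4]$ of $T_G$ that meet in at most a point. The vertex $p$ of the first segment closest to the second lies on $[u_i,u_j]$ for all $i\in\{1,2\}$ and $j\in\{3,4\}$. By Lemma~\ref{bcc},
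$$
d(\Theta u_i,\Theta u_j)=d(\Theta u_i,\Theta p)+d(\Theta p,\Theta u_j)-e_{ij},\qquad 0\le e_{ij}\le2\delta .
$$
In the overlap form all terms cancel except the $e_{ij}$. This proves the claim.

By Proposition~\ref{technical}(1), $\ell_{\Theta\Psi}$ lies in an $H$-bounded subspace. Lemma~\ref{cramer}(2), applied in that subspace to the equations of $\Psi$, gives $y\in L(\Psi)$ within $4B\delta$ of $\ell_{\Theta\Psi}$. Since $\sum c_i\xi_i(y)=0$, the inequality follows after increasing $C$.
\end{proof}

\section{Approximate Recurrences}\label{recurrences}

Fix $\Phi$, $w$ and $(s_k)$ as in Theorem~\ref{expansion}, and put $d=4n$. A quantity is \emph{controlled} if its absolute value is at most $(2+\|\Phi\|+|w|)^{Cn^C}$. We write $u\approx v$ if $u-v$ is controlled. In particular, the bound may not depend on $k$. Polynomials in a variable $z$ act on sequences by the rule $(zs)_k=s_{k+1}$.

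The ranks of the subgroups $\Phi^k(F_n)$ do not increase with $k$. Free groups are Hopfian, so $\Phi$ is injective on $\Phi^k(F_n)$ as soon as two consecutive ranks agree. Thus $\Phi$ maps $G=\Phi^n(F_n)$ injectively into itself. Moreover $V(G)\le\|\Phi^n\|$ is controlled.

A non-zero $P\in\Z[z]$ of degree at most $d$ is an \emph{$E_0$-relation at $K$} if its coefficients, and the numbers $(Ps)_k$ for $K\le k\le K+2d$, are bounded by $E_0$.

\begin{lemma}\label{local}
There is a controlled $E_0$ such that an $E_0$-relation exists at every $K\ge0$.
\end{lemma}

\begin{proof}
If $K<n$, take $P=1$. Otherwise apply Proposition~\ref{subgroup} with $g_i=\Phi^{n+i}(w)$, $\Psi=\Phi^{K-n}|G$ and $\Theta=\Phi^j$ for $0\le j\le2d$, and take $P=\sum c_iz^i$.
\end{proof}

To leave room for lattice reduction, put $E_1=2^d(3d+2)E_0$. From now on a \emph{relation} is an $E_1$-relation. For a relation $P$ and $\alpha\in\C$, define $\pi_{P,\alpha}\in\C[z]$ as follows. If $P(\alpha)\ne0$ then $\pi_{P,\alpha}=0$. Otherwise write $P=(z-\alpha)^eP_1$ with $P_1(\alpha)\ne0$, and let $\pi_{P,\alpha}$ be $P_1$ times the Taylor polynomial of $1/P_1$ at $\alpha$ of order $e-1$. This represents the idempotent of $\C[z]/(P)$ belonging to $\alpha$. Its degree is less than that of $P$, and its coefficients are controlled by Lemma~\ref{numbers}.

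The relations at different times may be different. The next lemma shows that they nevertheless split $(s_k)$ into the same components.

\begin{lemma}\label{patch}
Theorem~\ref{expansion} holds. Moreover, set $p_\alpha=0$ for those $\alpha$ that do not occur in it. There is a controlled $E_2$ such that
$$
\bigl|(\pi_{Q,\alpha}s)_k-p_\alpha(k)\alpha^k\bigr|\le E_2
$$
whenever $Q$ is a relation at $K$, $K\le k\le K+d$ and $|\alpha|>1$.
\end{lemma}

\begin{proof}
Choose a relation $P_k$ at each $k$ and define
$$
b^\alpha_k=(\pi_{P_k,\alpha}s)_k .
$$
We need only consider those $\alpha$ that are roots of some relation. For each $k$, at most $d$ of the $b^\alpha_k$ are non-zero. The polynomials $\pi_{P_k,\alpha}$ sum to $1$ unless $P_k$ is constant, and in that case $s_k\approx0$. Hence
\begin{equation}\label{sum}
s_k\approx\sum_\alpha b_k^\alpha .
\end{equation}

Let $Q$ be a relation at $K$ and let $K\le k\le K+d$. The polynomials $\pi_{Q,\alpha}$ and $\pi_{P_k,\alpha}$ represent the same idempotent modulo $\gcd(Q,P_k)$. Their difference is therefore $UQ+WP_k$ for some $U$ and $W$ of degree at most $d$. The coefficients of $U$ and $W$ solve a linear system with an integer matrix, and the entries of both sides are controlled. By Cramer's rule we may take these coefficients to be controlled. The definition of a relation now gives
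\begin{equation}\label{compare}
(\pi_{Q,\alpha}s)_k\approx b^\alpha_k .
\end{equation}

Apply \eqref{compare} with $Q=P_K$ and $k=K,\ldots,K+d$. The polynomial $(z-\alpha)^d\pi_{P_K,\alpha}$ is $P_K$ times a polynomial of degree less than $d$ with controlled coefficients. It follows that
\begin{equation}\label{global}
\bigl((z-\alpha)^db^\alpha\bigr)_K\approx\bigl((z-\alpha)^d\pi_{P_K,\alpha}s\bigr)_K\approx0\qquad\text{for all }K\ge0 .
\end{equation}
The first $d$ terms of $b^\alpha$ are also controlled.

Suppose that $|\alpha|\le1$. If $u=(z-\alpha)v$ then $|v_k|\le|v_0|+\sum_{i<k}|u_i|$. Using this $d$ times in \eqref{global} shows that $b_k^\alpha/(k+1)^d$ is controlled.

Suppose that $|\alpha|>1$. On bounded sequences, $z-\alpha$ has the inverse $-\sum_{i\ge0}\alpha^{-i-1}z^i$. Its norm is at most $1/(|\alpha|-1)$, which is controlled by Lemma~\ref{numbers}(2). By \eqref{global}, $b^\alpha$ differs by a controlled sequence from an element of the kernel of $(z-\alpha)^d$. That is,
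\begin{equation}\label{shadow}
b_k^\alpha\approx p_\alpha(k)\alpha^k
\end{equation}
for a polynomial $p_\alpha$ of degree less than $d$. Interpolation at $k=0,\ldots,d-1$ shows that the coefficients of $p_\alpha$ are controlled.

If $p_\alpha\ne0$ then $b_k^\alpha\ne0$ for all large $k$, so $\alpha$ is a root of $P_k$ for all large $k$. There are therefore at most $d$ such $\alpha$. Since $b_k^\alpha$ is a combination of $s_k,\ldots,s_{k+d}$ with bounded coefficients, and $s_k\le|w|\,\|\Phi^k\|$, each of them satisfies $|\alpha|\le\lambda(\Phi)$. Substituting our estimates into \eqref{sum} proves Theorem~\ref{expansion}. The last assertion follows from \eqref{compare} and \eqref{shadow}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dichotomy}]
Let $u_k=\sum p_\alpha(k)\alpha^k$. If every $p_\alpha$ vanishes we are in the first case. Otherwise $(s_k)$ grows exponentially. Fix $\alpha$ with $p_\alpha\ne0$, fix $j\ge1$, and let $A=\max_{k\le5nj}s_k$.

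For $K\ge n$, apply Proposition~\ref{subgroup} with $g_i=\Phi^{n+ij}(w)$ and $\Psi=\Phi^{K-n}|G$. We obtain a non-zero $P\in\Z[z]$ of degree at most $d$, with coefficients bounded by $B=(2nA)^{Cn^2}$, such that the numbers $(P(z^j)s)_k$ for $K\le k\le K+d^2$ are bounded independently of $K$. One such $P$ serves for infinitely many $K$.

The sequence $v=P(z^j)u$ is then $O(K^d)$ on the intervals $[K,K+d^2]$ for these $K$. It satisfies a linear recurrence of order at most $d^2$ whose roots all lie outside the unit circle. Running this recurrence backwards contracts exponentially, so $v=0$. Considering the leading term of $p_\alpha$ gives $P(\alpha^j)=0$. By Lemma~\ref{numbers},
$$
\frac j{Cn^2}\le j\,h(\alpha)=h(\alpha^j)\le\log((d+1)B)\le Cn^2\log(2nA).
$$
Thus $2nA\ge2^{j/(Cn^4)}$. This also holds for $j=0$, and taking $j=\lfloor K/5n\rfloor$ gives the stated inequality.

For some $K$ polynomial in the length of the input, this lower bound exceeds $E(K+1)^{4n}$. Computing $s_0,\ldots,s_K$ then decides between the two cases.
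\end{proof}

Applying Theorem~\ref{dichotomy} to the generators shows that
\begin{equation}\label{gap}
\lambda(\Phi)>1\quad\Longrightarrow\quad\lambda(\Phi)\ge2^{1/(Cn^5)} .
\end{equation}

\section{Computing the Growth Rate}\label{computing}

Let $m$ be the length of the input, so that $n\le m$ and $\|\Phi\|\le2^{Cm}$. Controlled numbers then have polynomially many digits. We apply section~\ref{recurrences} to each of the sequences $s_k=|\Phi^k(a_i)|$. We use common values of $E_0$, $E_1$ and $E_2$, which can be computed from the input. Write $\lambda=\lambda(\Phi)$.

Theorem~\ref{expansion} bounds the polynomials $p_\alpha$ only from above. We must check that a term of modulus $\lambda$ becomes visible in polynomial time.

\begin{lemma}\label{visible}
There is an integer $K\le Cm^C$, computable from $m$, with the following property. If $\lambda>1$ then there are a generator $a_i$, a number $\alpha$ with $|\alpha|=\lambda$, and $k\in[K,K+d]$ such that $|p_\alpha(k)\alpha^k|>4E_2$.
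\end{lemma}

\begin{proof}
Add the expansions of Theorem~\ref{expansion} for the $n$ generators. This expresses $\|\Phi^k\|$ as a sum of at most $nd$ terms $p_\alpha(k)\alpha^k$ and an error of at most $nE(k+1)^d$. The largest modulus that occurs is $\lambda$. By Lemma~\ref{numbers}, all smaller moduli, and also the number $1$, are at most $(1-\eta)\lambda$, where $1/\eta$ is controlled.

There is therefore a controlled integer $k_0$ at which the error and the terms of smaller modulus contribute at most $\lambda^{k_0}/2$ in total. Since $\|\Phi^{k_0}\|\ge\lambda^{k_0}$, one of the terms with $|\alpha|=\lambda$ has $|p_\alpha(k_0)|\ge1/(2nd)$. The integer $k_0$ may be exponential in $m$. However, Lagrange interpolation at $K,\ldots,K+d-1$ shows that for every $K$,
$$
\max_{K\le k<K+d}|p_\alpha(k)|\ge\frac1{2nd^2\,(k_0+K+d)^d}.
$$
The logarithms of $k_0$ and $E_2$ are polynomial in $m$. By \eqref{gap}, $\lambda^K$ times the right side exceeds $4E_2$ when $K=Cm^C$ for a suitable $C$.
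\end{proof}

\begin{proof}[Proof of Theorem~\ref{algorithm}]
If $\Phi^n$ is trivial then $\lambda=0$. Otherwise $\Phi$ is injective on the non-trivial subgroup $\Phi^n(F_n)$, so $\lambda\ge1$. Let $K$ be as in Lemma~\ref{visible}, and do the following for each generator.
\begin{description}
\item[(1)] Compute $s_K,\ldots,s_{K+3d}$.
\item[(2)] To each $Q\in\Z[z]$ of degree at most $d$, associate the vector in $\Z^{3d+2}$ consisting of its coefficients and the numbers $(Qs)_K,\ldots,(Qs)_{K+2d}$. These vectors form a lattice of rank $d+1$. By Lemma~\ref{local} and the choice of $E_1$, lattice reduction finds a relation $Q$ at $K$.
\item[(3)] For each root $\alpha$ of $Q$ with $|\alpha|>1$, compute the numbers $(\pi_{Q,\alpha}s)_k$, $K\le k\le K+d$, to within $E_2$. Keep $\alpha$ if one of the computed values exceeds $2E_2$ in absolute value.
\end{description}
By Lemma~\ref{numbers}, polynomially many digits of the roots suffice for step (3) and for comparing moduli. The whole procedure thus takes polynomial time.

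Lemma~\ref{patch} shows that each root we keep has $p_\alpha\ne0$, and hence $|\alpha|\le\lambda$. If $\lambda>1$ then Lemmas~\ref{patch} and~\ref{visible} give a generator and a number $\alpha$ of modulus $\lambda$ with $|(\pi_{Q,\alpha}s)_k|>3E_2$ for some $k\in[K,K+d]$. This $\alpha$ must be a root of $Q$, and it is kept. So $\lambda$ is the largest modulus of a root that is kept, or $1$ if none is kept.

Finally, suppose that $\lambda=|\alpha|$ where $Q(\alpha)=0$. Let $M$ be the rational companion matrix of $Q$. Then $\lambda^2=\alpha\bar\alpha$ is an eigenvalue of $M\otimes M$, so $\lambda$ is a root of $\det(z^2-M\otimes M)$. Factoring this polynomial and approximating its roots gives the minimal polynomial of $\lambda$ and an isolating interval.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{applications}]
Composing with a Nielsen automorphism, or with the Artin automorphism of a crossing, adds a bounded number of rules to the programs for the words $\Phi(a_i)^{\pm1}$. This proves (1) and (2). For (3) we invert one fold at a time, as in \cite{HM}. The map of roses defined by $\Phi$ factors as a subdivision and at most $m$ folds of single edges. Each fold has a homotopy inverse that sends every edge to a path of length at most five. The composition of these inverses gives programs of polynomial size for a representative of the outer class of $\Phi^{-1}$.
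\end{proof}

\section{Folding}\label{folding}

We return to the notation of section~\ref{main}. In this section we show that solutions of the equations of $\Psi$ close to $\ell_\Psi$ come from homomorphisms. The construction makes only those folds that are needed to tighten the words of $I$.

\begin{lemma}\label{realize}
Suppose that $\Psi$ is injective. If $x\in L(\Psi)$ is rational and sufficiently close to $\ell_\Psi$, then a positive multiple of $x$ is the length vector of a homomorphism.
\end{lemma}

\begin{proof}
For $x\in L(\Psi)$ and $g,g'\in S$, put $d_x(g,g')=x(g^{-1}g')$. This function is symmetric and vanishes on the diagonal. If $x$ is close to $\ell_\Psi$ then every overlap form has the same sign at $x$ as at $\ell_\Psi$. So $d_x$ satisfies the four point condition, with repeated points allowed. By \cite{Buneman}, $d_x$ is induced by a map from $S$ to a finite metric tree $Y_x$ that is spanned by the image. We name points of $Y_x$ by their preimages in $S$.

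Let $a$ be a basis element of $G$ or its inverse. The map $g\mapsto ag$ preserves $d_x$ where it is defined. It therefore extends to an isometry from the subtree spanned by $S\cap a^{-1}S$ to the subtree spanned by $aS\cap S$. By composition, each reduced word in $G$ defines a partial isometry of $Y_x$, possibly with empty domain.

We claim that if $x$ is sufficiently close to $\ell_\Psi$ then no non-trivial reduced word has a fixed point. When $x=\ell_\Psi$, the tree $Y_x$ is the subtree of the target Cayley tree spanned by $\Psi(S)$, and the word $g$ acts by a restriction of $\Psi(g)$. Since $\Psi$ is injective, no non-trivial word has a fixed point. For the same reason there is $R$ such that every reduced word of length $R$ has empty domain.

Suppose that the claim fails along a sequence $x\to\ell_\Psi$. After passing to a subsequence, there is a single non-trivial reduced word which either has length $R$ and non-empty domain for all these $x$, or is shorter and has a fixed point for all these $x$. Follow such a point through the letters of the word. Each letter $a$ moves a point $p\in[g,g']$, at some distance $t$ from $g$, to the corresponding point of $[ag,ag']$. Passing to a further subsequence, we may assume that at each step $g$ and $g'$ are constant and $t$ converges. A point of $Y_x$ is determined by its distances to the points $u\in S$, and the distances
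$$
d(p,u)=\max\{d_x(g,u)-t,\ d_x(g',u)-d_x(g,g')+t\}
$$
are continuous in $x$ and $t$. So the limiting steps fit together in $Y_{\ell_\Psi}$. There the word has non-empty domain, respectively a fixed point. This contradiction proves the claim.

Now let $x$ be rational, and rescale it so that its coordinates are even integers. All branch points of $Y_x$ are then at integer distance from $S$. Subdivide $Y_x$ into edges of length one. The partial isometries are simplicial, and they generate an equivalence relation on oriented edges. By the claim, no edge is equivalent to its reverse, and no two distinct edges with the same initial vertex are equivalent. Assign a letter to each equivalence class, with inverse letters for opposite classes. Every geodesic edge path in $Y_x$ is then labelled by a reduced word.

Define a homomorphism $\theta$ from $G$ to the free group on these letters by sending each basis element $a$ to the label of $[1,a]$. The segments $[1,a^{-1}]$ and $[a,1]$ have the same label, so the same description holds for $a^{-1}$. If $ag\in S$ is a reduced word, then $[a,ag]$ has the same label as $[1,g]$. By induction on length, $\theta(g)$ is the label of $[1,g]$ for all $g\in S$. Hence $\theta(g^{-1}g')$ is the label of $[g,g']$ for all $g,g'\in S$. This label is reduced, so $\ell_\theta=x$.
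\end{proof}

\begin{remark}\label{recover}
Proposition~\ref{technical} contains the estimate of \cite{HM} for maps of roses. Let $\Phi$ be an automorphism of $G=F_n$, and take $A=\|\Phi\|$, $\Psi=\Phi^{-1}$ and $w_i=\Phi(a_i)$. Apply Lemma~\ref{cramer}(2) at $\ell_\Psi$, with $\delta=1$, to the equations of $\Psi$ together with the forms $x(w_i)$. We get a rational $y\in L(\Psi)$ within $B$ of $\ell_\Psi$ with $y(w_i)=0$. For small rational $\epsilon>0$, Lemma~\ref{realize} gives $\ell_\theta=N(\ell_\Psi+\epsilon y)$ for some $\theta$ and $N$. The words $\theta(w_i^{\pm1})$ have length $N$, and by the equations of $\Psi$ they begin with distinct letters. So $\ell_\theta=N\ell_\Psi$ and $y=0$. Thus $|\Phi^{-1}(a_i)|\le B$.
\end{remark}

\section{Proof of Proposition~\ref{technical}}\label{degrees}

We first express lengths as degrees. For a $2\times2$ matrix $M$ put
$$
f(M)=M_{11}+\sqrt2\,M_{12}+\sqrt3\,M_{21}+\sqrt6\,M_{22}.
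$$
This is non-zero on every non-zero integer matrix. Assign a $2\times2$ matrix of indeterminates to each basis element of $G$, and assign its adjugate to the inverse element. For $g\in I$, let $f_g$ be the value of $f$ on the product corresponding to the reduced word $g$. This is a polynomial of degree at most $2A$ in at most $4n$ variables.

\begin{lemma}\label{degree}
For every $\Psi$ one can substitute elements of $\Z[t]$ for the indeterminates so that, for each $g\in I$, the polynomial $f_g$ becomes a non-zero polynomial in $t$ of degree $2\ell_\Psi(g)$.
\end{lemma}

\begin{proof}
Let $N_j$ be the product of the column $(j,1)^{\mathsf T}$ and the row $(1,-j)$. Then $N_j^2=0$, and a product $N_{j_1}\cdots N_{j_r}$ is non-zero whenever consecutive indices differ. Define a representation $\rho$ of the target of $\Psi$ in $SL_2(\Z[t])$ by sending its $i^{\rm th}$ basis element to $(1+tN_{2i})(1+tN_{2i+1})$. A reduced word of length $r$ is sent to a product of $2r$ factors $1\pm tN_j$ in which consecutive indices differ. This product has degree $2r$, and its leading coefficient is a non-zero integer matrix. For each basis element $a$ of $G$, substitute the entries of $\rho\Psi(a)$.
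\end{proof}

In particular, no $f_g$ is identically zero. Consider the map $(f_g)_{g\in I}$ on the open set where no $f_g$ vanishes. Let $Z\subset(\C^*)^I$ be the Zariski closure of its image. This is an irreducible variety of some dimension $D\le4n$.

Let $\Trop(Z)$ be the set of $x\in\R^I$ with the following property: for every non-zero polynomial vanishing on $Z$, the maximum of $\langle e,x\rangle$ over its exponent vectors $e$ is attained at least twice. A polynomial vanishing on $Z$ is an identity among the $f_g$. After the substitution of Lemma~\ref{degree}, its terms of highest degree in $t$ must cancel. Hence $\ell_\Psi\in\Trop(Z)$ for every $\Psi$.

By the theorem of Bieri and Groves \cite{BG} (see also section~3.3 of \cite{MaS}), $\Trop(Z)$ is a finite union of polyhedral cones, each of dimension exactly~$D$.

\begin{lemma}\label{cones}
The linear span of each of these cones is $H$-bounded.
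\end{lemma}

\begin{proof}
We first show that any $D+1$ coordinates satisfy a non-trivial polynomial relation on $Z$ in which every exponent is less than $H$. At a general point the Jacobian of $(f_g)$ has rank $D$. Choose $D$ of the indeterminates that realize this rank, and fix the others at that point. The restricted map still has dense image in $Z$, so it suffices to find a relation among $D+1$ polynomials of degree at most $2A$ in $D$ variables.

There are $H^{D+1}$ monomials in these polynomials with all exponents less than $H$. They lie in a vector space of dimension at most
$$
\bigl(2A(D+1)H\bigr)^D\le(10nA)^{4n}H^D<H^{D+1}.
$$
They are therefore linearly dependent, which gives the relation.

Now let $\sigma$ be one of the cones and let $L$ be its span. Since $\dim L=D$, there is a set $J$ of $D$ coordinates such that $L\to\R^J$ is an isomorphism. For $g\notin J$, take the relation just found among the coordinates in $J\cup\{g\}$. Each point of $\sigma$ lies in one of the finitely many hyperplanes $\langle e-e',x\rangle=0$, where $e\ne e'$ are exponent vectors of this relation. Since $\sigma$ has interior in $L$, one of these hyperplanes contains $L$. Its coefficients are integers bounded by $H$. The coefficient of $x(g)$ is non-zero, because the coordinates in $J$ are independent on $L$. This is the required formula for $x(g)$.
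\end{proof}

We have shown that all length vectors lie in a finite union of $H$-bounded subspaces. This proves item (1) of Proposition~\ref{technical}.

Suppose that $\Psi$ is injective. By Lemma~\ref{realize}, the same union contains every rational point in some neighborhood of $\ell_\Psi$ in $L(\Psi)$. The equations of $\Psi$ have integer coefficients, so these points are dense in the neighborhood. The union is closed and hence contains the whole neighborhood. A non-empty open subset of $L(\Psi)$ cannot be covered by finitely many proper subspaces, so one of the $H$-bounded subspaces contains $L(\Psi)$. This proves item (2). \qed

\end{document}
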